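\documentclass[a4paper,twoside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\rH}{\mathrm H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\et}{\mathrm{et}}
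\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\newcommand{\defn}[1]{\textbf{\boldmath #1}}

\begin{document}

\title{Hyperbolic varieties with the same \'etale homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small\textbf{Abstract} --- We show that hyperbolic varieties are in general not determined by their \'etale homotopy types. In every dimension $n\ge5$ we construct arbitrarily many pairwise non-birational smooth projective varieties over $\Q$ whose \'etale homotopy types are isomorphic over that of $\Q$. They have ample cotangent bundle and are finite and unramified over a product of hyperbolic curves. So the theorem of Schmidt and Stix on subvarieties of such products does not extend even to \'etale coverings of these subvarieties. In the other direction, a smooth projective variety that is finite over a product of hyperbolic curves is determined by its \'etale homotopy type up to finitely many possibilities.
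\end{quotation}

\section{Introduction}

\subsection{Hyperbolicity and anabelian geometry}
Let $k$ be a finitely generated extension of $\Q$. A hyperbolic curve over $k$ is determined by its fundamental group, viewed as an extension of the absolute Galois group $G_k$. This conjecture of Grothendieck \cite{Gr} was proven by Tamagawa \cite{Ta} for affine curves and by Mochizuki \cite{Mo} in general.

In higher dimension the Lefschetz theorem prevents such a statement, since a variety of dimension at least $3$ has the same fundamental group as all of its smooth ample divisors. Schmidt \cite{Sc} and Schmidt--Stix \cite{SS} proposed to use instead the whole \'etale homotopy type $X_\et$, together with its map to $k_\et=BG_k$, and asked which varieties can be recovered from it. They proved the following.

\begin{theorem}[\cite{SS} Cor.~1.3]\label{thm:SS}
Two smooth, geometrically connected $k$-varieties, each of which is a locally closed subscheme of a product of hyperbolic curves, are isomorphic if their \'etale homotopy types are isomorphic over $k_\et$.
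\end{theorem}

Carlson \cite{Ca} has since settled Grothendieck's isomorphism conjecture for iterated fibrations in hyperbolic curves. Some hypothesis on the varieties is necessary: the \'etale homotopy type is invariant under $\mathbb A^1$-homotopy, and non-isomorphic abelian varieties can have isomorphic Tate modules at all primes \cite{Zr}. But rational curves and abelian varieties are precisely what hyperbolicity excludes. The natural higher-dimensional form of Grothendieck's conjecture is therefore the question:
\begin{quote}
\emph{Is a hyperbolic variety over $k$ determined by its \'etale homotopy type over $k_\et$?}
\end{quote}

\subsection{Main results}
The answer is no, even for very strong notions of hyperbolicity.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $r\ge2$. There exist a product $B$ of projective hyperbolic curves over $\Q$, a smooth closed subvariety $X_0\subset B$ of dimension $n$, and geometrically connected \'etale coverings $X_1,\dots,X_r$ of $X_0$ with the following properties.
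\begin{enumerate}
\item The \'etale homotopy types of $X_1,\dots,X_r$ are isomorphic over $B_\et$, hence over $\Q_\et$.
\item The varieties $X_1,\dots,X_r$ are pairwise non-birational over $\C$.
\item For $1\le i\le r$, the cotangent bundle of $X_i$ is ample and globally generated, and $X_i\to B$ induces an isomorphism of fundamental groups.
\end{enumerate}
\end{theorem}

By base change we obtain such examples over every field of characteristic zero. Being finite over $B$, the varieties $X_i$ are Kobayashi hyperbolic, have Stein universal covering spaces, and have only finitely many points in every finitely generated extension of $\Q$. To our knowledge, they are the first smooth projective hyperbolic varieties shown not to be determined by their \'etale homotopy types.

The ambiguity in Theorem~\ref{thm:main} is unbounded, but our second result shows that it is always finite. Two subgroups $U,U'$ of a finite group $\Gamma$ are \defn{Gassmann equivalent} if $\Gamma/U$ and $\Gamma/U'$ have the same permutation character. We use the same term for the corresponding subextensions of a Galois extension with group $\Gamma$.

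\begin{theorem}\label{thm:finite}
Let $X$ and $Y$ be smooth projective geometrically connected varieties over a finitely generated extension $k$ of\/ $\Q$, with $X_\et\cong Y_\et$ over $k_\et$. Let $f:X\to B$ be a morphism to a product of projective hyperbolic curves which is generically finite onto its image $\Sigma$.

Then there is a generically finite surjection $g:Y\to\Sigma$ such that $k(X)$ and $k(Y)$ are Gassmann equivalent over $k(\Sigma)$. If $f$ is finite, then so is $g$. In particular, for a given $X$ the varieties $Y$ lie in finitely many birational classes, and in finitely many isomorphism classes if $f$ is finite.
\end{theorem}

Theorem~\ref{thm:finite} is obtained by refining the point counting argument of \cite{SS}. It shows that $X_0$ is determined by its \'etale homotopy type among all smooth projective varieties. Hence:

\begin{corollary}
For smooth projective varieties over $\Q$, the property of being determined by the \'etale homotopy type is not inherited by \'etale coverings.
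\end{corollary}

The examples also show that the homotopy type does not detect rational points.

\begin{corollary}\label{cor:points}
There are a number field $k$ and smooth projective geometrically connected $k$-varieties $X$ and $Y$, with ample cotangent bundles and finite over a product of hyperbolic curves, such that $X_\et\cong Y_\et$ over $k_\et$, while $X(k)\ne\varnothing$ and $Y(k)=\varnothing$.
\end{corollary}

\begin{remarks}
(i) The $X_i$ have $\pi_2^\et\cong\hat\Z$. Thus Theorem~\ref{thm:main} does not bear on anabelian conjectures for varieties of type $K(\pi,1)$, and Corollary~\ref{cor:points} does not bear on the section conjecture for curves.

(ii) By Voevodsky \cite{Vo}, the \'etale topoi of the $X_i$ are pairwise inequivalent over that of $\Q$. The information is lost in the passage from the topos to its homotopy type.

(iii) Our method needs $n\ge5$. We do not know whether Theorem~\ref{thm:main} holds for $n=2,3,4$.
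\end{remarks}

\subsection{On the method}
No morphism of varieties is available to induce the isomorphisms in Theorem~\ref{thm:main}. We construct them by obstruction theory, using the following criterion.

\begin{definition}\label{def:linked}
Let $X\to W$ and $Y\to W$ be morphisms of smooth projective geometrically connected varieties over a number field $k\subset\C$.
\begin{enumerate}
\item We call $X\to W$ a \defn{Lefschetz morphism} if $X(\C)\to W(\C)$ is $(\dim X)$-connected.
\item Let $\ell$ be a prime. We call $X$ and $Y$ \defn{$\ell$-linked over $W$} if there are a smooth projective variety $S$ over $W$, a connected Galois covering $\tilde S\to S$ whose group has odd order prime to $\ell$, and Gassmann equivalent subgroups $U,U'$ of this group, such that $X\cong\tilde S/U$ and $Y\cong\tilde S/U'$ over $W$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $X\to W$ and $Y\to W$ be Lefschetz morphisms over a number field $k$, with $\dim X=\dim Y\ge5$. Assume that $W(k_v)=\varnothing$ for every real place $v$ of $k$. If $X$ and $Y$ are $\ell$-linked over $W$ for every prime $\ell$, then $X_\et\cong Y_\et$ over $W_\et$.
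\end{theorem}

It is essential that $S$ may depend on $\ell$. In the examples we use a $p$-group at all primes $\ell\neq p$, and a $q$-group at $\ell=p$.

Gassmann equivalence is the classical source of number fields with the same zeta function \cite{Pe} and of isospectral manifolds \cite{Su}. Prasad \cite{Pr} and Arapura--Katz--McReynolds--Solapurkar \cite{AKMS} used an integral version of it to find non-isomorphic varieties with the same Jacobian, the same integral cohomology or the same motive. These are the closest earlier results. They concern additive invariants, on which linear combinations of correspondences act. Such a linear combination gives a stable map between homotopy types, and our task is to desuspend it. The Lefschetz hypothesis places this problem in the metastable range, where the only obstruction is a stable Hopf invariant \cite{Mg}, \cite{CR}, \cite{Kl}. The main observation is that this invariant vanishes when the linear combination is an \emph{orthogonal} matrix.

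Choosing an equivalence independently at each prime is a fibrewise, profinite form of Zabrodsky's mixing of homotopy types \cite{Za}. The finite groups that we use are built from Burnside's groups with outer class-preserving automorphisms \cite{Bu}, and the varieties from the Godeaux--Serre construction \cite{Se1}.

\subsection{Outline}
Section~\ref{sec:local} contains the facts on sections of local systems that we need, including an injectivity statement for the transfer. Theorem~\ref{thm:criterion} is proven in section~\ref{sec:criterion}. In section~\ref{sec:examples} we construct the examples and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:points}. Section~\ref{sec:finite}, which is independent of the others, proves Theorem~\ref{thm:finite}. Our fibrations have no preferred section, so we need a Hopf invariant that is natural for unpointed spaces. It is provided in the appendix.

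\subsection*{Notation and conventions}
\'Etale coverings are finite. For a variety $X$ over $k$ we write $\bar X$ for its base change to an algebraic closure. Limits and fibres of spaces and spectra are taken in the homotopy sense. A map is \defn{$m$-connected} if its fibres are $(m-1)$-connected. A space is \defn{$\pi$-finite} if it is truncated and has finite $\pi_0$ and finite homotopy groups. A connected $\pi$-finite space is \defn{$\ell$-finite} if these groups are $\ell$-groups.

The \'etale homotopy type of a smooth variety is profinite by \cite{AM} Thm.~11.1. We regard it as a pro-object in the $\infty$-category of $\pi$-finite spaces. An equivalence of such objects over $k_\et$ gives an isomorphism over $k_\et$ in the homotopy category of Isaksen \cite{Is} that is used in \cite{SS}; see \cite{Ho} \S5 and \cite{BHH} for the comparison. In Theorem~\ref{thm:finite} an isomorphism of the latter, weaker kind suffices. For a field extension $k'/k$ in characteristic zero we have $(X_{k'})_\et\cong X_\et\times_{k_\et}k'_\et$. This follows from the fibre sequence $\bar X_\et\to X_\et\to k_\et$ of \cite{HHW} and the invariance of $\bar X_\et$ under extension of algebraically closed fields.

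\section{Sections of local systems}\label{sec:local}

In this section $k$ is a number field, and all varieties are smooth, projective and geometrically connected.

\subsection{Local systems of spaces}\label{sec:locsys}
A \defn{local system} on $X$ is a locally constant \'etale sheaf $F$ of truncated spaces or spectra. We denote its space or spectrum of global sections by $\Sec(X,F)$, and we omit pull-backs from the notation. For a tower $F_\bullet=(\cdots\to F_2\to F_1)$ of local systems we put
\[
\Sec(X,F_\bullet)=\lim_j\Sec(X,F_j).
\]

If $X_\et=(K_i)_i$, then the local systems with $\pi$-finite stalks form the colimit over $i$ of the categories of functors from $K_i$ to $\pi$-finite spaces, see \cite{Ho} \S4. Consequently, any functor from $\pi$-finite spaces to truncated spaces or spectra can be applied to such local systems stalk by stalk, compatibly with natural transformations and with pull-back.

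Since $k$ is countable, a variety has only countably many truncated \'etale hypercoverings of finite type, up to isomorphism. So its homotopy type is given by a countable tower of $\pi$-finite spaces. For a morphism $Y\to W$, we represent $Y_\et\to W_\et$ by a map of towers and pass to the fibres. This gives a tower $F_\bullet$ of local systems on $W$ with $\pi$-finite stalks such that
\begin{equation}\label{eq:represent}
\Map_{W_\et}(X_\et,Y_\et)\simeq\Sec(X,F_\bullet)
\end{equation}
for every variety $X$ over $W$.

\begin{lemma}\label{lem:connected}
Let $Y\to W$ be a Lefschetz morphism with $\dim Y=n$. Let $F_\bullet$ be a tower of local systems on $W$ with $\pi$-finite stalks such that $\Sec(Y,F_\bullet)\ne\varnothing$. Then there is a map of such towers $F'_\bullet\to F_\bullet$ on $W$ such that the stalks of $F'_\bullet$ are $(n-1)$-connected and $\Sec(Y,F'_\bullet)\ne\varnothing$.
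\end{lemma}

\begin{proof}
For a local system $E$ on $W$ with $(n-1)$-truncated $\pi$-finite stalks, the map $\Sec(W,E)\to\Sec(Y,E)$ is an equivalence. Indeed, this holds for the complex points, because the fibre of $Y(\C)\to W(\C)$ is $(n-1)$-connected. It then holds over $\bar k$ by the comparison theorem \cite{AM} \S12, and over $k$ by Galois descent.

Let $s\in\Sec(Y,F_\bullet)$. Its image in $\Sec(Y,\tau_{\le n-1}F_\bullet)$ therefore comes from a section of $\tau_{\le n-1}F_\bullet$ over $W$. We take for $F'_\bullet$ the fibre of $F_\bullet\to\tau_{\le n-1}F_\bullet$ over this section. By construction $s$ lifts to $F'_\bullet$.
\end{proof}

\subsection{Cohomological bounds}
We say that $S$ \defn{has no real points} if $S(k_v)=\varnothing$ for every real place $v$. This property passes to all varieties over $S$.

\begin{lemma}\label{lem:cd}
Assume that $S$ has no real points, and let $M$ be a local system of finite abelian groups on $S$. If\/ $\rH^j(\bar S,M)=0$ for $j>m$, then $\rH^j(S,M)=0$ for $j>m+2$. In particular, $\rH^j(S,M)=0$ for $j>2\dim S+2$.
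\end{lemma}

\begin{proof}
Put $K=\RG(\bar S,M)$, a complex of $G_k$-modules with finite cohomology in degrees at most $m$. For a real place $v$, the groups $\rH^j(k_v,K)$ are periodic in $j$ for $j>m$. They are also the cohomology groups of the quotient of $S(\bar k_v)$ by complex conjugation, which acts freely. So they vanish for large $j$, and hence for all $j>m$.

For a finite $G_k$-module $A$, the map $\rH^j(k,A)\to\bigoplus_{v\text{ real}}\rH^j(k_v,A)$ is bijective for $j\ge3$ and surjective for $j=2$, see \cite{Mi} I, 4.10 and 4.16. By d\'evissage, the fibre of $\RG(k,K)\to\bigoplus_{v\text{ real}}\RG(k_v,K)$ has no cohomology in degrees greater than $m+2$. The lemma follows.
\end{proof}

For an \'etale covering $\pi:X\to S$ and a local system $D$ of spectra on $S$, summation over the fibres defines a map $\tr:\pi_*\pi^*D\to D$. On sections it induces the \defn{transfer} $\Sec(X,D)\to\Sec(S,D)$.

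\begin{proposition}\label{prop:transfer}
Let $\pi:X\to S$ be an \'etale covering of degree prime to $\ell$, and let $S\to W$ be a morphism such that $X\to W$ is Lefschetz. Assume that $W$ has no real points and that $n=\dim X\ge4$. Let $D_\bullet$ be a tower of local systems of spectra on $W$, whose homotopy groups are finite $\ell$-groups and vanish in degrees less than $2n$. Then
\[
\tr:\pi_0\Sec(X,D_\bullet)\longrightarrow\pi_0\Sec(S,D_\bullet)
\]
is injective.
\end{proposition}

\begin{proof}
For a local system $M$ of finite abelian $\ell$-groups on $W$, let $J(M)$ be the kernel of $\tr:\pi_*\pi^*M\to M$ on $S$. As the degree is prime to $\ell$, we have $\pi_*\pi^*M=M\oplus J(M)$. For $j<n$, the composite
\[
\rH^j(\bar W,M)\longrightarrow\rH^j(\bar S,M)\longrightarrow\rH^j(\bar X,M)
\]
is bijective, so $\rH^j(\bar S,J(M))=0$. The dual of $J(M)$ is $J(M^\vee)$. Poincar\'e duality thus gives $\rH^j(\bar S,J(M))=0$ for $j>n$ as well, and Lemma~\ref{lem:cd} yields
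\[
\rH^j(S,J(M))=0\qquad\text{for }j>n+2.
\]

The fibre of $\pi_*\pi^*D_j\to D_j$ has the homotopy sheaves $J(\pi_iD_j)$, where $i\ge2n$. Hence its spectrum of sections has no homotopy in degrees less than $2n-(n+2)=n-2$. In particular, its $\pi_0$ and $\pi_1$ vanish. By the Milnor sequence, $\pi_0$ of the limit over $j$ vanishes, and this limit is the fibre of the transfer.
\end{proof}

\section{From Gassmann equivalence to homotopy equivalence}\label{sec:criterion}

This section is devoted to the proof of Theorem~\ref{thm:criterion}.

\subsection{Orthogonal intertwiners}
For a finite set $\Omega$, we equip $\Z_\ell[\Omega]$ with the bilinear form for which $\Omega$ is an orthonormal basis. Put $e_\Omega=\sum_{x\in\Omega}x$. The augmentation is the pairing with $e_\Omega$, and we denote its kernel by $I_\Omega$.

\begin{lemma}\label{lem:isometry}
Let $\Gamma$ be a group of odd order prime to $\ell$, and let $\Omega$ and $\Omega'$ be transitive $\Gamma$-sets with the same permutation character. Then there is a $\Gamma$-equivariant isometry $u:\Z_\ell[\Omega]\to\Z_\ell[\Omega']$ with $u(e_\Omega)=e_{\Omega'}$. In particular, $u$ preserves the augmentation.
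\end{lemma}

\begin{proof}
Since $|\Omega|=|\Omega'|$ is a unit, $\Z_\ell[\Omega]$ is the orthogonal sum of $\Z_\ell e_\Omega$ and $I_\Omega$, and likewise for $\Omega'$. So we need a $\Z_\ell$-point of the scheme $T$ of equivariant isometries $I_\Omega\to I_{\Omega'}$.

Over the unramified extension of $\Z_\ell$ generated by the $|\Gamma|$-th roots of unity, the group ring is a product of matrix rings. Both modules decompose into isotypic parts, with the same multiplicities $m_\chi$. By transitivity, the trivial character does not occur. As $|\Gamma|$ is odd, no other irreducible character $\chi$ equals its dual $\bar\chi$. The form puts the $\chi$-part and the $\bar\chi$-part in perfect duality. An isometry thus amounts to an arbitrary isomorphism of the $\chi$-parts, for one $\chi$ from each pair $\{\chi,\bar\chi\}$. Therefore $T$ is a torsor under a form of $\prod_{\{\chi,\bar\chi\}}\mathrm{GL}_{m_\chi}$. It has an $\F_\ell$-point by Lang's theorem, and this point lifts to $\Z_\ell$ by smoothness.
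\end{proof}

\subsection{Transport of sections}
Fix $\ell$ and $n\ge2$. In the appendix we construct, naturally in an unpointed space $F$, a space $Q(F)$, a spectrum $D(F)$, and maps
\[
F\longrightarrow Q(F)\xrightarrow{\ h\ }\Omega^\infty D(F)
\]
together with a null-homotopy of the composite. Here $Q(F)$ is the space of sections of the augmentation $\Sph[F]\to\Sph$ of the $\ell$-complete suspension spectrum, and $h$ is the Hopf invariant. In this subsection we replace $Q$ and $D$ by their truncations $\tau_{\le3n}$, and we write $P(F)$ for the fibre of the truncated map $h$. Lemma~\ref{lem:finitesets} and Proposition~\ref{prop:metastable} give the following.

\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} For a non-empty finite set $\Omega$, the set $\pi_0Q(\Omega)$ consists of the elements $\sigma=\sum\sigma_y\,y$ of $\Z_\ell[\Omega]$ of augmentation $1$. The group $\pi_0D(\Omega)$ embeds into $\Z_\ell[\Omega]^{\otimes2}$, where
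\[
h(\sigma)=\sum_y\sigma_y\;y\otimes y-\sigma\otimes\sigma .
\]
\item\label{H2} Let $F$ be $(n-1)$-connected and $\ell$-finite. Then the homotopy groups of $Q(F)$ and $D(F)$ are finite $\ell$-groups, those of $D(F)$ vanish in degrees less than $2n$, and $F\to P(F)$ is $(3n-2)$-connected.
\end{enumerate}

\begin{proposition}\label{prop:transport}
Let $X\to W$ be a Lefschetz morphism, where $n=\dim X\ge5$ and $W$ has no real points, and let $Y$ be $\ell$-linked to $X$ over $W$. Let $F_\bullet$ be a tower of local systems on $W$ with $(n-1)$-connected $\ell$-finite stalks. If\/ $\Sec(Y,F_\bullet)\ne\varnothing$, then $\Sec(X,F_\bullet)\ne\varnothing$.
\end{proposition}

\begin{proof}
Choose $\tilde S\to S$ as in Definition~\ref{def:linked}, with group $\Gamma$. The coverings $X$ and $Y$ of $S$ correspond to $\Gamma$-sets $\Omega$ and $\Omega'$. Via $S_\et\to B\Gamma$, we regard truncated spaces and spectra with $\Gamma$-action as local systems on $S$. For a local system $E$ on $S$, a section over $X$ is then the same as a map $\Omega\to E$, and similarly for $Y$. We are thus given a map
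\[
s:\Omega'\longrightarrow F_\bullet
\]
on $S$, and we look for a map $\Omega\to F_\bullet$.

\smallskip\noindent\emph{Step 1: a stable section.}
Choose $u$ as in Lemma~\ref{lem:isometry}. Since $|\Gamma|$ is prime to $\ell$, every $\ell$-complete spectrum $E$ with $\Gamma$-action satisfies
\begin{equation}\label{eq:invariants}
\pi_0(E^{h\Gamma})=(\pi_0E)^\Gamma .
\end{equation}
We apply this to the spectra of maps from $\Omega$ to $\Sph[\Omega']$ and to $\Sph$. It follows that $x\mapsto u(x)$ lifts to a coherently equivariant map $\Omega\to\Omega^\infty\Sph[\Omega']$, whose augmentation is equivariantly homotopic to the constant map $1$. So we obtain an equivariant map $\sigma:\Omega\to Q(\Omega')$ that induces $u$ on $\pi_0$. Put
\[
t=Q(s)\circ\sigma\ \in\ \Sec(X,Q(F_\bullet)).
\]

\smallskip\noindent\emph{Step 2: the Hopf invariant of $t$ vanishes.}
By \ref{H2} and Proposition~\ref{prop:transfer}, it is enough to show that the transfer of $h(t)\in\pi_0\Sec(X,D(F_\bullet))$ is zero. By naturality of $h$ and of the transfer, $\tr h(t)$ is the image of $\tr h(\sigma)$ under
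\[
\pi_0\big(D(\Omega')^{h\Gamma}\big)\longrightarrow\pi_0\Sec(S,D(\Omega'))\xrightarrow{\ D(s)\ }\pi_0\Sec(S,D(F_\bullet)).
\]
By \eqref{eq:invariants} and \ref{H1}, the first group embeds into $\Z_\ell[\Omega']^{\otimes2}$. Write $u(x)=\sum_yu_{yx}\,y$. Then
\[
\tr h(\sigma)=\sum_{x\in\Omega}h(u(x))
=\sum_y\Big(\sum_xu_{yx}\Big)\,y\otimes y\;-\;\sum_{y,y'}\Big(\sum_xu_{yx}u_{y'x}\Big)\,y\otimes y' .
\]
The first inner sum is $1$, because $u(e_\Omega)=e_{\Omega'}$. The second is $\delta_{yy'}$, because $u$ is orthogonal. Hence $\tr h(\sigma)=0$, and so $h(t)=0$. Thus $t$ lifts to a section $t'\in\Sec(X,P(F_\bullet))$.

\smallskip\noindent\emph{Step 3: desuspension.}
Let $E_j$ be the fibre of $F_j\to P(F_j)$ over $t'$. This is a local system on $X$, and by \ref{H2} its stalks are $\pi$-finite and $(3n-3)$-connected. Since $n\ge5$, we have $3n-2>2n+2$. By Lemma~\ref{lem:cd}, the groups $\rH^{i+1}(X,\pi_iE_j)$ and $\rH^i(X,\pi_iE_j)$ therefore vanish for all $i\ge 3n-2$. Obstruction theory shows that $\Sec(X,E_j)$ is non-empty and connected. The limit of a countable tower of such spaces is non-empty, and any of its points gives a point of $\Sec(X,F_\bullet)$.
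\end{proof}

\subsection{Assembling the primes}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $n=\dim X$, and let $F_\bullet$ represent $Y_\et\to W_\et$ as in \eqref{eq:represent}. The identity of $Y_\et$ is a section over $Y$, so Lemma~\ref{lem:connected} provides $F'_\bullet\to F_\bullet$. A simply connected $\pi$-finite space is naturally the product of its $\ell$-completions. These are $\ell$-finite, and almost all of them are contractible. We obtain towers $F'_{\bullet,\ell}$ with
\[
\Sec(-,F'_\bullet)=\prod_\ell\Sec(-,F'_{\bullet,\ell}).
\]
Each factor is non-empty for $Y$, and hence for $X$ by Proposition~\ref{prop:transport}. Thus there is a map
\[
\gamma:X_\et\longrightarrow Y_\et
\]
over $W_\et$. We show that every such map is an equivalence.

Both fundamental groups map isomorphically to that of $W$, so $\gamma$ is an isomorphism on $\pi_1$. By the profinite Whitehead theorem (\cite{AM} Thm.~4.3) and the Hochschild--Serre spectral sequence, it remains to show that
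\[
\gamma^*:\rH^*(\bar Y,M)\longrightarrow\rH^*(\bar X,M)
\]
is bijective for every prime $\ell$ and every local system $M$ of finite abelian $\ell$-groups on $W$. Choose $S$ as in Definition~\ref{def:linked} for this $\ell$. By Lemma~\ref{lem:isometry}, the direct images of $M$ under $X\to S$ and $Y\to S$ are isomorphic. So source and target are finite groups of the same order, and it suffices to prove injectivity.

By the Lefschetz property, some $\eta\in\rH^2(\bar W,\Z_\ell(1))$ restricts to an ample class on $\bar X$. The coverings $X$ and $Y$ have the same degree over $S$. Hence $\eta^n$ has the same non-zero degree on $\bar X$ and on $\bar Y$. As $\gamma^*$ preserves $\eta^n$, it is compatible with the trace isomorphisms $\rH^{2n}(-,\Z_\ell(n))\cong\Z_\ell$. It also preserves cup products, so it is injective by Poincar\'e duality on $\bar Y$.
\end{proof}

\section{The examples}\label{sec:examples}

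We fix $n\ge5$ and $r\ge2$. All varieties are defined over $\Q$ unless we say otherwise.

\subsection{The finite groups}\label{sec:groups}
For an odd prime $p$, let $H_p$ be the additive group of $\F_{p^2}$. Let it act on $N_p=\F_{p^2}\times\F_{p^2}$ by
\[
a\cdot(v,w)=(v,\,w+av),
\]
and put $\Gamma_p=N_p\rtimes H_p$. The map $c_p(a)=(0,a^p)$ is a cocycle of $H_p$ with values in $N_p$. The coboundaries are the maps $a\mapsto(0,av)$ with $v\in\F_{p^2}$. Hence the class of $c_p$ in $\rH^1(H_p,N_p)$ is non-zero. On the subgroup generated by one element $a$, however, $c_p$ is the coboundary given by $v=a^{p-1}$. For $\lambda\in\F_p$, every element $(\lambda c_p(a),a)$ of $\Gamma_p$ is therefore conjugate to $(0,a)$. It follows that the subgroups
\begin{equation}\label{eq:gassmann}
H_{p,\lambda}=\{(\lambda c_p(a),a)\mid a\in H_p\}\subset\Gamma_p\qquad(\lambda\in\F_p)
\end{equation}
are pairwise Gassmann equivalent.

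Now choose distinct odd primes $p,q\equiv1\bmod r$, and elements $\zeta_p\in\F_p^\times$ and $\zeta_q\in\F_q^\times$ of order $r$. Put $N=N_p\times N_q$ and $H=H_p\times H_q$. Let $z$ generate a cyclic group of order $r$, and let it act on $N$ by the scalars $(\zeta_p,\zeta_q)$. We define
\[
G=N\rtimes\big(H\times\langle z\rangle\big).
\]
For $(\lambda,\mu)\in\F_p\times\F_q$, the cocycle $(\lambda c_p,\mu c_q)$ defines a homomorphism
\[
\rho_{\lambda,\mu}:H\longrightarrow N\rtimes H\subset G .
\]
We denote its graph by $U_{\lambda,\mu}\subset G\times H$.

\begin{lemma}\label{lem:conjugate}
The subgroups $U_{\lambda,\mu}$ and $U_{\lambda',\mu'}$ are conjugate in $G\times H$ if and only if $(\lambda',\mu')=(\zeta_p^i\lambda,\zeta_q^i\mu)$ for some $i$.
\end{lemma}

\begin{proof}
Since $H$ is abelian, the graphs are conjugate if and only if the two homomorphisms are conjugate under $G$. Every element of $G$ has the form $\nu z^i\rho_{\lambda,\mu}(a)$ with $\nu\in N$ and $a\in H$. The last factor centralizes $\rho_{\lambda,\mu}$. Conjugation by $z^i$ multiplies the cocycle by $(\zeta_p^i,\zeta_q^i)$, and conjugation by $\nu$ changes it by a coboundary. Finally, the class of $(\lambda c_p,\mu c_q)$ in $\rH^1(H,N)$ determines $(\lambda,\mu)$, as one sees by restriction to $H_p$ and $H_q$.
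\end{proof}

\subsection{The varieties}
We choose a product
\[
B=C_1\times\dots\times C_b,\qquad b=4n+1,
\]
of projective hyperbolic curves, such that $C_1$ has a geometrically connected Galois covering with group $H$ and $C_2$ has no real points. For $C_2$ we can take $x^4+y^4+z^4=0$. For $C_1$ we can take a general complete intersection curve of large degree in $\PP(\Q[H]^2)/H$, since the non-free locus has codimension at least $2$. Let $B'\to B$ be the resulting $H$-covering, and put
\[
W=B\times\PP^n.
\]
Then $W$ has no real points.

\begin{lemma}\label{lem:Z}
There are a smooth projective variety $Z$ of dimension $n$ with a free $G$-action and a $G$-invariant Lefschetz morphism $Z\to W$, such that $X_0=Z/G$ has the following properties.
\begin{enumerate}
\item The map from $X_0$ to the product of any $2n+1$ of the curves $C_j$ is a closed immersion. In particular, $X_0$ is a closed subvariety of $B$.
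\item No non-trivial automorphism of $B_\C$ maps $X_{0,\C}$ to itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\Q[G]^{n+1}$, and let $\PP$ be the space of lines in $V$. The averaging map $V\to V^G$ defines a $G$-invariant linear projection
\[
\PP\smallsetminus\Lambda\longrightarrow\PP(V^G)=\PP^n,
\]
whose centre $\Lambda$ has codimension $n+1$. Every eigenspace of an element $g\ne1$ of $G$ has codimension at least $(n+1)|G|/2$ in $V$. So the union of $\Lambda$ and the non-free locus has codimension at least $n+1$ in $\PP$. Let $R=\PP/G$, and let $R^\circ\subset R$ be the complement of the image of this union. It is smooth.

Embed $B\times R$ in a projective space. Let $X_0$ be its intersection with a general rational linear subspace of codimension $e=b+\dim R-n$. Then $X_0$ lies in $B\times R^\circ$ and is smooth of dimension $n$. Its preimage $Z\subset B\times\PP$ is an \'etale $G$-covering of $X_0$. We apply the Lefschetz theorem for finite morphisms (\cite{FL} Thm.~9.1) to the map from the smooth variety $B\times\PP$ to the projective space. It shows that the inclusion of $Z$ into $B\times\PP$ is $n$-connected on complex points. The inclusion of $\PP\smallsetminus\Lambda$ into $\PP$ is $(2n+1)$-connected, and $\PP\smallsetminus\Lambda$ is a vector bundle over $\PP^n$. Hence $Z\to W$ is a Lefschetz morphism.

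Containing a given subscheme of length $2$ is a condition of codimension $2e$ on the linear subspace. The subschemes of length $2$ of $B\times R^\circ$ that lie in a fibre of the projection to $2n+1$ given curves form a family of dimension
\[
2(b+\dim R)-(2n+1)=2e-1.
\]
So a general $X_0$ contains none of them. This proves (a).

The group $\Aut(B_\C)$ is finite. For $\beta\ne1$ in this group, the pairs of distinct points of $B\times R^\circ$ of the form $(x,t)$, $(\beta x,t')$ form a family of dimension $b+2\dim R<2e$. A general $X_0$ contains no such pair. So if $\beta$ preserves the image of $X_0$ in $B$, then it fixes this image pointwise. But a general $X_0$ does not lie over the fixed locus of $\beta$. This proves (b).
\end{proof}

The map $Z\to B$ is an isomorphism on geometric fundamental groups. So $\tilde Z=Z\times_BB'$ is geometrically connected, and it is a Galois covering of $X_0$ with group $G\times H$. We define
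\[
X_{\lambda,\mu}=\tilde Z/U_{\lambda,\mu}.
\]
These are \'etale coverings of $X_0$, and hence varieties over $W$.

\begin{lemma}\label{lem:linked}
\
\begin{enumerate}
\item Each $X_{\lambda,\mu}\to W$ is a Lefschetz morphism.
\item For $\ell\ne p$, the varieties $X_{\lambda,\mu}$ and $X_{\lambda',\mu}$ are $\ell$-linked over $W$.
\item For $\ell\ne q$, the varieties $X_{\lambda,\mu}$ and $X_{\lambda,\mu'}$ are $\ell$-linked over $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $U_{\lambda,\mu}$ maps isomorphically to $H$, which acts freely on $W'=B'\times\PP^n$. Therefore
\[
X_{\lambda,\mu}\times_WW'\cong\tilde Z=Z\times_WW'.
\]
So $X_{\lambda,\mu}(\C)$ and $Z(\C)$ have the same homotopy fibre over $W(\C)$, and (a) follows.

The group $E=N_p\cdot U_{\lambda,\mu}$ and the Sylow $q$-subgroup $U$ of $U_{\lambda,\mu}$ do not depend on $\lambda$. Since $U$ centralizes $N_p$, we have $E=\Gamma_p\times U$. In this product, $U_{\lambda,\mu}=H_{p,\lambda}\times U$. Now $\tilde Z/U\to\tilde Z/E$ is a Galois covering with group $\Gamma_p$, of order $p^6$. The varieties $X_{\lambda,\mu}$, for $\lambda\in\F_p$, are its quotients by the Gassmann equivalent subgroups \eqref{eq:gassmann}. This proves (b), and (c) is symmetric.
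\end{proof}

\subsection{Proof of the main theorem}
For $i=1,\dots,r$ we put $X_i=X_{\zeta_p^i,\,1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) By Lemma~\ref{lem:linked}~(b), the $X_i$ are pairwise $\ell$-linked over $W$ for all $\ell\ne p$. Lemma~\ref{lem:conjugate} gives isomorphisms
\[
X_i\cong X_{1,\,\zeta_q^{-i}}
\]
over $X_0$. So by Lemma~\ref{lem:linked}~(c) the $X_i$ are also pairwise $p$-linked over $W$. By Theorem~\ref{thm:criterion}, their homotopy types are isomorphic over $W_\et$, and hence over $B_\et$.

\smallskip
(c) The statement on fundamental groups follows from Lemma~\ref{lem:linked}~(a). The map $f_i:X_i\to B$ is unramified, so $\Omega^1_{X_i}$ is a quotient of $f_i^*\Omega^1_B$ and is globally generated. Let $T$ be an irreducible curve in $X_{i,\C}$. By Lemma~\ref{lem:Z}~(a), at most $2n$ of the maps $T\to C_j$ are constant. So at least $2n+1$ of them are non-constant. Again by Lemma~\ref{lem:Z}~(a), the restriction of $\Omega^1_{X_i}$ to $T$ is a quotient of the sum of the pull-backs of the corresponding $\Omega^1_{C_j}$, and is thus ample. A globally generated vector bundle which is ample on every curve is ample, by Gieseker's lemma (\cite{La} Prop.~6.1.7).

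\smallskip
(b) We work over $\C$. Being finite over $B$, the varieties $X_i$ contain no rational curves. Hence a birational map from $X_i$ to $X_{i'}$ is an isomorphism $\varphi$.

We first show that $\varphi$ lies over an automorphism of $B$. For each $m$, the composite $X_i\to X_{i'}\to C_m$ induces a surjection of topological fundamental groups
\[
\prod_j\pi_1(C_j)=\pi_1(X_i)\longrightarrow\pi_1(C_m).
\]
The images of the factors are commuting normal subgroups of a hyperbolic surface group. So only one of them is non-trivial, say the one with index $j$. The Albanese variety of $X_i$ is the product of the Jacobians of the curves. It follows that $X_i\to C_m\subset\Jac(C_m)$ factors through $\Jac(C_j)$, and hence through a morphism $C_j\to C_m$. Together these morphisms give $\beta:B\to B$ with $f_{i'}\varphi=\beta f_i$. The same argument for $\varphi^{-1}$ provides an inverse of $\beta$.

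Now $\beta$ preserves $X_0$, so $\beta=1$ by Lemma~\ref{lem:Z}~(b). Thus $\varphi$ is an isomorphism of coverings of $X_0$, and the subgroups of $G\times H$ that define $X_i$ and $X_{i'}$ are conjugate. By Lemma~\ref{lem:conjugate} there is an $m$ with $(\zeta_p^{i'},1)=(\zeta_p^{i+m},\zeta_q^m)$. The second coordinate shows that $r$ divides $m$, and the first then shows that $i=i'$.
\end{proof}

\subsection{Rational points}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
Write $X_i=\tilde Z/U_i$ for $i=1,2$, and choose a finite morphism $X_0\to\PP^n$. By Hilbert's irreducibility theorem, the fibre of $\tilde Z$ over some rational point of $\PP^n$ is the spectrum of a field. Let $k$ be the residue field of its image in $X_1$. Let $x\in X_1(k)$ be the corresponding point, and let $x_0\in X_0(k)\subset B(k)$ be the image of $x$. The Galois action on the torsor $\tilde Z_{x_0}$ is given by a homomorphism $G_k\to G\times H$ with image $U_1$. The groups $U_1$ and $U_2$ have the same order and are not conjugate. So $X_2$ has no $k$-point over $x_0$.

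Embed $B_k$ in its Albanese variety $A$, sending $x_0$ to $0$. The set $B(k)$ is finite by Faltings' theorem, and $A(k)$ is finitely generated. Hence there is an $m\geq1$ with $B(k)\cap mA(k)=\{x_0\}$. Let $B''\to B_k$ be the pull-back of multiplication by $m$ on $A$. Then $B''$ is a product of projective hyperbolic curves, and the image of $B''(k)$ in $B(k)$ is $\{x_0\}$.

Put $X=X_1\times_BB''$ and $Y=X_2\times_BB''$. Then $X(k)\neq\varnothing$ and $Y(k)=\varnothing$. Both varieties are geometrically connected with ample cotangent bundle by Theorem~\ref{thm:main}~(c). The equivalence of Theorem~\ref{thm:main}~(a) pulls back along the covering $B''_\et\to B_\et$ to an equivalence $X_\et\cong Y_\et$ over $B''_\et$, and hence over $k_\et$.
\end{proof}

\section{Finiteness of the ambiguity}\label{sec:finite}

Let $k$ be a finitely generated extension of $\Q$, and let $X$ and $Y$ be smooth projective geometrically connected $k$-varieties. The proof of \cite{SS} Prop.~4.6, which builds on \cite{Ta}, decides whether a fibre has a point over a finite field. We use the same argument to count these points.

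\begin{proposition}\label{prop:count}
Let $\gamma:Y_\et\to X_\et$ be an isomorphism over $k_\et$, and let $f:X\to B$ be a morphism to a product of projective hyperbolic curves, all of whose components are non-constant. Then there is a morphism $g:Y\to B$ with the following property. After spreading out over a suitable integral scheme $T$ of finite type over $\Z$ with function field $k$, we have
\[
|f^{-1}(x)(\F)|=|g^{-1}(x)(\F)|
\]
for every finite field $\F$ and every $\F$-valued point $x$ of the model of $B$.
\end{proposition}

\begin{proof}
Each component of $f_\et\gamma$ has open image on fundamental groups. By Mochizuki's theorem, in the form of \cite{SS} Thm.~3.2, it is induced by a morphism from $Y$ to the corresponding curve. By \cite{SS} Lemma~2.9, the resulting morphism $g:Y\to B$ satisfies $g_\et=f_\et\gamma$ in the homotopy category.

Fix a prime $\ell$. Choose a regular $T$ with $\ell$ invertible, over which $X$, $Y$ and the curves have smooth projective models to which $f$ and $g$ extend. We denote the models by the same letters. By \cite{SS} Lemma~2.2, the existence of an isomorphism $Y_\et\cong X_\et$ over $B_\et$ on generic fibres is preserved by \'etale base change of $T$. So we may assume that $x$ lies over a closed point $t\in T$ with residue field $\F$.

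As shown in the proof of \cite{SS} Prop.~4.6, after replacing $T$ by a Nisnevich neighbourhood of $t$ there is an \'etale covering $B'\to B$ such that the image of $B'_t(\F)$ in $B_t(\F)$ is exactly $\{x\}$. Let $X'$ and $Y'$ be its pull-backs. Then
\[
|X'_t(\F)|=|B'_t(\F)|\cdot|f^{-1}(x)(\F)|,\qquad
|Y'_t(\F)|=|B'_t(\F)|\cdot|g^{-1}(x)(\F)|.
\]
By \cite{SS} Lemma~2.2 and Prop.~2.3, the geometric generic fibres of $X'$ and $Y'$ have isomorphic $\ell$-adic cohomology, as Galois modules. By smooth proper base change and the Lefschetz trace formula, the left hand sides are therefore equal. We conclude by dividing by $|B'_t(\F)|\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We discard the constant components of $f$ and apply Proposition~\ref{prop:count}. In the model of $B$, the images of $f$ and $g$ are closed subsets with the same closed points, so they coincide. A fibre over a closed point is finite if and only if its number of points over finite extensions is bounded. Hence the open sets over which $f$ and $g$ are finite coincide as well. Thus $g$ is generically finite onto $\Sigma$, and it is finite if $f$ is.

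Let $\Gamma$ be the group of a finite Galois extension of $k(\Sigma)$ that contains $k(X)$ and $k(Y)$. It defines an \'etale covering of a dense normal open subscheme of the model of $\Sigma$. By the \v Cebotarev density theorem (\cite{Se2} Thm.~7), every element of $\Gamma$ is a Frobenius element at a closed point of this open subscheme. By Proposition~\ref{prop:count}, it has the same number of fixed points on the $\Gamma$-sets corresponding to $k(X)$ and to $k(Y)$. So the two fields are Gassmann equivalent.

The kernel of a permutation representation is determined by its character. Hence $k(Y)$ is one of the finitely many intermediate fields of the Galois closure of $k(X)/k(\Sigma)$. If $f$ is finite, then $Y$ is the normalization of $\Sigma$ in this field.
\end{proof}

\appendix
\section{The Hopf invariant without base points}

The stable Hopf invariant measures the failure of a stable map to commute with the diagonals, see \cite{CR} and \cite{Kl}. For pointed spaces it is classical that it is the complete obstruction to desuspension in the metastable range \cite{Mg}. We give a version that uses no base point and verify this property for it.

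\subsection{Definition}
Fix a prime $\ell$. All spectra, smash products and homotopy orbits are $\ell$-completed. For a space $F$ we write $\Sph[F]=\Sigma^\infty_+F$, and we let $\varepsilon:\Sph[F]\to\Sph$ be the augmentation. We denote by $Q(F)$ the space of sections of $\varepsilon$, and we put
\[
I(F)=\fib(\varepsilon),\qquad D(F)=\big(I(F)\wedge I(F)\big)_{h\Sigma_2}.
\]

For a bounded below spectrum $E$, let $\cN(E)$ be the genuine $\Sigma_2$-fixed points of the norm $E\wedge E$, see \cite{HHR}. We use three standard properties.
\begin{enumerate}
\item There is a natural fibre sequence $(E\wedge E)_{h\Sigma_2}\to\cN(E)\to E$.
\item There is a natural map $\cN(E)\to E\wedge E$, whose restriction to $(E\wedge E)_{h\Sigma_2}$ is the transfer.
\item For $E=\Sph[F]$, the equivariant map $F\to F\times F$ induces a natural section $\Delta:E\to\cN(E)$ of the sequence in (a). Its composite with the map in (b) is the usual diagonal.
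\end{enumerate}

A point $\sigma\in Q(F)$ splits $\Sph[F]$ as $\Sph\oplus I(F)$. We obtain a projection $\rho_\sigma:\Sph[F]\to I(F)$ and a null-homotopy of $\rho_\sigma\sigma$, both functorial in $(F,\sigma)$. Consider the composite
\[
\Sph\xrightarrow{\ \sigma\ }\Sph[F]\xrightarrow{\ \Delta\ }\cN(\Sph[F])\xrightarrow{\ \cN(\rho_\sigma)\ }\cN(I(F)).
\]
Its projection to $I(F)$ is $\rho_\sigma\sigma$. So the null-homotopy lifts it to a map $h(\sigma):\Sph\to D(F)$. This defines a natural map
\[
h:Q(F)\longrightarrow\Omega^\infty D(F),
\]
the \defn{Hopf invariant}.

There is an evident natural map $F\to Q(F)$. The identity functor of spaces is corepresented by the point, and $D(\ast)=0$. By the Yoneda lemma, the space of natural maps $F\to\Omega^\infty D(F)$ is therefore contractible. So the restriction of $h$ to $F$ has a canonical natural null-homotopy, and we obtain a natural map $F\to\fib(h)$.

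\begin{lemma}\label{lem:finitesets}
Let $\Omega$ be a non-empty finite set. Then $\pi_0Q(\Omega)$ is the set of elements of $\Z_\ell[\Omega]$ of augmentation $1$. The transfer embeds $\pi_0D(\Omega)$ into $\Z_\ell[\Omega]^{\otimes2}$, and for $\sigma=\sum\sigma_y\,y$ it sends $h(\sigma)$ to
\[
\sum_y\sigma_y\;y\otimes y-\sigma\otimes\sigma .
\]
\end{lemma}

\begin{proof}
The first statement holds because $\varepsilon$ is split. The spectrum $I(\Omega)$ is a finite sum of copies of $\Sph$. Hence $\pi_0D(\Omega)=\Sym^2I_\Omega$. This group is torsion free, so the transfer $ab\mapsto a\otimes b+b\otimes a$ is injective. We have $\rho_\sigma(y)=y-\sigma$. By (b) and (c), the image of $h(\sigma)$ is thus $\sum_y\sigma_y\,(y-\sigma)\otimes(y-\sigma)$. Since $\sum\sigma_y=1$, this is the stated element.
\end{proof}

\subsection{The metastable range}

\begin{proposition}\label{prop:metastable}
Let $F$ be an $(n-1)$-connected $\ell$-finite space, with $n\ge2$. Then the homotopy groups of $Q(F)$ and $D(F)$ are finite $\ell$-groups, and those of $D(F)$ vanish in degrees less than $2n$. The map $F\to\fib(h)$ is $(3n-2)$-connected. This remains true if $h$ is replaced by $\tau_{\le3n}h$.
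\end{proposition}

\begin{proof}
The assertions concern a single space, so we may now choose a base point. The reduced homology groups of $F$ are finite $\ell$-groups. Hence completion has no effect on $I(F)=\Sigma^\infty F$ or on $D(F)$, we have $Q(F)=\Omega^\infty\Sigma^\infty F$, and the statements on homotopy groups follow.

For an arbitrary pointed space $F$, let $F=L_1F\subset L_2F\subset\cdots$ be the filtration by word length of the free $E_\infty$-space on $F$ whose unit is the base point. The quotient $L_jF/L_{j-1}F$ is the extended power $(F^{\wedge j})_{h\Sigma_j}$. The union maps naturally to $\Omega^\infty\Sigma^\infty F$, by an equivalence if $F$ is connected \cite{Ma}. The map $h$ and its null-homotopy on $F$ induce a natural map $L_2F/F\to\Omega^\infty D(F)$. By adjunction we obtain a natural endomorphism $\theta$ of $D(F)$.

We claim that $\theta$ is an equivalence. Modulo $\ell$, the functor $D$ on pointed spaces is homogeneous of degree $2$ and preserves filtered colimits. By \cite{Go} \S\S3 and 5, it is therefore enough to check the claim on the second cross effect at $(S^0,S^0)$. Write $S^0\vee S^0=\{o,x,y\}$ with base point $o$, and put $a=x-o$ and $b=y-o$. The cross effect is a copy of $\Sph$, generated by $ab\in\pi_0D(S^0\vee S^0)$. This generator comes from the point $(x,y)$ of $L_2$, whose image in $Q$ is $x+y-o$. By Lemma~\ref{lem:finitesets}, the transfer of $h(x+y-o)$ is
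\[
x\otimes x+y\otimes y-o\otimes o-(x+y-o)^{\otimes2}=-(a\otimes b+b\otimes a).
\]
So $\theta(ab)=-ab$, which proves the claim.

We return to the given $F$. The $j$-th extended power is $(jn-1)$-connected. By the claim and the Freudenthal theorem, $L_2F/F\to\Omega^\infty D(F)$ is $(4n-1)$-connected. The map $L_2F/F\to Q(F)/F$ is $(3n-1)$-connected. Hence $Q(F)/F\to\Omega^\infty D(F)$ is $3n$-connected. Moreover, $F\to Q(F)$ is $(2n-1)$-connected and $F\to\ast$ is $n$-connected. By the Blakers--Massey theorem, the first of the maps
\[
F\longrightarrow\fib\big(Q(F)\to Q(F)/F\big)\longrightarrow\fib(h)\longrightarrow\fib(\tau_{\le3n}h)
\]
is $(3n-2)$-connected. The other two are $(3n-1)$-connected, and the proposition follows.
\end{proof}

\end{document}
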